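\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{result}{Result}
\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cS}{\mathcal S}
\newcommand{\vr}{\mathbf r}
\newcommand{\va}{\mathbf a}
\newcommand{\vk}{\mathbf k}
\newcommand{\vq}{\mathbf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\pp}{\mathsf p}
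\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Low-temperature phases of magic angle graphene]{Low-temperature phases of interacting electrons\\ in magic angle graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Magic angle twisted bilayer graphene (TBG) can become an orbital ferromagnet at low temperature. The flat-band interacting Hamiltonian of chiral TBG has exact ferromagnetic ground states, and we prove that their Chern order survives at positive temperature in the thermodynamic limit. At every magic angle, with or without spin and valley, and at every integer filling with a matching background charge, each ergodic low-temperature equilibrium state has a nearly integer Chern polarization. At odd filling this forces spontaneous breaking of the symmetries that reverse the Chern number. At every nontrivial integer filling it yields a first-order transition in the conjugate field. The result is stable under all small periodic short-range perturbations, including band dispersion and same-sublattice tunneling. The proof needs no spectral gap, reflection positivity or cluster expansion, and it applies in the presence of Goldstone modes. It is a Peierls argument in which domain walls are located by weak measurements and the free energy of a domain is bounded by covering the plane with copies of it.
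\end{abstract}

\maketitle

\section{Introduction}

At three-quarter filling of its flat bands, magic angle twisted bilayer graphene (TBG) aligned with boron nitride shows magnetic hysteresis and an anomalous Hall effect up to a few kelvin \cite{Sharpe,Serlin}. The usual explanation starts from the Bistritzer--MacDonald (BM) model \cite{BM} at the chiral limit \cite{TKV}, whose flat bands come in pairs with opposite Chern numbers. Projecting the Coulomb repulsion onto them gives the flat-band interacting (FBI) Hamiltonian. Slater determinants that fill some of these bands and leave the others empty are exact ground states \cite{KV,Bultinck,TBG4}.

The mathematical study of this Hamiltonian was begun by Becker, Lin and Stubbs \cite{BLS}. For one spin and one valley they showed that the two ferromagnets are the only uniformly half-filled, translation invariant Slater ground states. The Hartree--Fock ground state manifold was studied further in \cite{SBL}. Stubbs, Ragone, MacDonald and Lin \cite{SRML} then found all many-body ground states on a finite momentum grid, with spin and valley included. They point out that their argument degenerates in the thermodynamic limit, and they list the behavior beyond the chiral limit as an open direction.

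To explain an observed phase, these states must survive three things at once: infinite volume, positive temperature, and the terms that the solvable model omits. Quantum Monte Carlo simulations find an Ising transition at positive temperature, both for one spin and valley \cite{Pan} and for eight bands at odd filling \cite{Zhang}. We know of no proof that the model orders at any positive temperature.

The established methods do not apply. Quantum Pirogov--Sinai theory \cite{BKU,DFF} and the bottleneck method of Yin and Lucas \cite{YL} perturb a classical Hamiltonian, while Kennedy's argument for the anisotropic Heisenberg ferromagnet \cite{Kennedy} starts from product ground states. The FBI Hamiltonian has no classical part to expand around. Its ground states have different Chern numbers, and the symmetries that exchange them cannot be applied just inside a contour. With spin or valley, the ground states form continuous families and have gapless Goldstone modes \cite{TBG5}. In this paper we give a Peierls argument that works in this setting.

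\subsection{Notation}

Many-body operators carry a hat, and $\dG(A)$ is the second quantization of a one-body operator $A$. A state is a positive normalized functional. If $\mathcal E$ is an event defined by commuting observables, $\sigma(\mathcal E)$ is its probability in the state $\sigma$. Lattice distances are in the maximum norm, and $\jp x=1+|x|$. The constants $c,C>0$ depend only on the unperturbed model and on a basis fixed in Lemma~\ref{lem:wannier}. Further dependence is shown by subscripts.

The flat bands consist of $n$ copies of a space $\fh$ and $n$ copies of its complex conjugate $\bar\fh$. We call these the two \emph{chiralities}. The model of \cite{BLS} has $n=1$, and including spin and valley gives $n=4$. The background charge neutralizes $m$ of the $2n$ copies, so $\nu=m-n$ is the filling measured from charge neutrality. A ferromagnet fills $q$ copies of $\fh$ and $m-q$ copies of $\bar\fh$, where $q$ belongs to
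\[
 Q=\{q\in\ZZ:\ 0\le q\le n,\ 0\le m-q\le n\}.
\]
The difference of the fillings of the two chiralities is the \emph{Chern polarization}. For a ferromagnet it is $2q-m$. In TBG this is the Chern number of the state, up to a sign convention \cite{BHZ}.

\subsection{Main results}

\begin{result}[Main result. Informal version of Theorem~\ref{thm:main}]\label{res:main}
Add any sufficiently small periodic short-range interaction to the FBI Hamiltonian, and let the temperature $T\ge0$ be sufficiently low. Then for every ergodic equilibrium state there is a $q\in Q$ such that the fillings of the two chiralities are close to $q$ and $m-q$.
\end{result}

The perturbation need not respect any internal symmetry, and its allowed size does not shrink as $T\to0$.

\begin{result}[Informal version of Corollaries~\ref{cor:lro} and \ref{cor:first}]
In the same regime every equilibrium state has long-range Chern order. If $m$ is odd, no ergodic equilibrium state has zero polarization. For $0<m<2n$, the polarization jumps as its conjugate field is varied.
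\end{result}

\begin{result}[Informal version of Theorem~\ref{thm:tbg}]
The main result applies to the interacting BM model projected onto its central bands, near any magic angle and near the chiral limit. At low temperature, $C_{2z}\mathcal T$ is spontaneously broken in the half-filled model of \cite{BLS}. Time reversal is spontaneously broken in the model with spin and valley at $\nu=\pm1,\pm3$.
\end{result}

\subsection{Discussion and open questions}\label{sec:discussion}

The proof has three parts. First, commutators of projected densities show that the Hamiltonian dominates a classical Potts energy of certain occupation numbers. So a domain wall costs energy proportional to its length. Second, we show that a domain of any shape cannot pay for its wall. If its free energy were below the equilibrium value by a fixed amount per unit of perimeter, we could cover the plane with pieces of it, glue them at a smaller cost, and violate the variational principle. Third, the walls have to be found. Measuring everywhere would cost energy proportional to the area, so we measure only where a wall is likely to be discovered.

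Result~\ref{res:main} is an analogue of Zahradn\'ik's completeness theorem for classical models \cite{Zahradnik}; see also \cite{BKL,BK}. The use of the variational principle is in the spirit of Simon and Sokal \cite{SS}. The random covering is Matheron's dead leaves model \cite{Matheron}, and the gluing adapts localization in Fock space \cite{Lewin}. The idea of recovering one-body operators from densities through holomorphy appears for TBG in \cite{SRML} and goes back to Berezin \cite{Berezin}. Proposition~\ref{prop:zero} is an infinite-volume counterpart of the main theorem of \cite{SRML}.

The results have the following limits.
\begin{enumerate}
\item For $\nu=0$ our Hamiltonian is exactly that of \cite{BLS,SRML}. For $\nu\ne0$, matching the background to the filling changes it by a periodic one-body Hartree term. Under the flat metric condition of \cite{TBG4} this term is a chemical potential. In general it can be restored only if its nonconstant part is small enough to count as a perturbation.
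\item The thresholds come from compactness and are not explicit. We make no claim at the experimental value of the same-sublattice tunneling.
\item The interaction must decay rapidly. Double-gate screening is covered, but the single-gate potential of \cite{Pan} is not.
\end{enumerate}
We do not determine which $q$ occur when $Q$ has more than two elements. Entropy is expected to favor the smallest $|2q-m|$ \cite{Zhang}. The Hall conductance of the thermal states and the nature of the critical point also remain open.

\subsection{Organization}
\begin{itemize}
\item Section~\ref{sec:model} defines the model and its equilibrium states.
\item Section~\ref{sec:prop} proves lower and upper bounds on the local energy.
\item Section~\ref{sec:statement} states Theorem~\ref{thm:main} and derives its corollaries.
\item Section~\ref{sec:domain} bounds the free energy of a single domain.
\item Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.
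\item Section~\ref{sec:tbg} applies it to TBG.
\item Appendix~\ref{app:grid} treats the limit of finite momentum grids.
\end{itemize}

\section{The Flat-Band Interacting Hamiltonian in Infinite Volume}\label{sec:model}

\subsection{The flat bands}

Let the moir\'e lattice $\Gamma\subset\RR^2$ act on $L^2(\RR^2;\CC^d)$ by $\psi\mapsto g_\va\psi(\cdot-\va)$, where $\va\mapsto g_\va$ is a unitary representation on $\CC^d$. Let $\fh$ be a closed invariant subspace, with orthogonal projection $P$. On $\bar\fh$ we use the conjugate action.

\begin{assumption}\label{ass:band}
The Bloch fibers of $\fh$ have constant finite dimension $M\ge1$. Locally in the momentum $\vk$ they have orthonormal bases that are smooth in $(\vk,\vr)$. There is a smooth, nowhere vanishing $\vv:\RR^2\to\CC^d$ such that each element of $\fh$ is $\vv$ times an entire function of $r_1+ir_2$.
\end{assumption}

\begin{assumption}\label{ass:V}
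The Fourier transform $\widehat V$ of the interaction is even and strictly positive. The function $\widehat V^{1/2}$ is smooth, and it and all its derivatives are polynomially bounded.
\end{assumption}

Assumption~\ref{ass:band} is verified for TBG in Proposition~\ref{prop:tbg}. Assumption~\ref{ass:V} holds for the double-gate potential, a positive multiple of $\tanh(d_0|\vq|)/|\vq|$.

We identify $2\Gamma$ with $\ZZ^2$ and call its points \emph{sites}. The unit cell of $2\Gamma$ at the site $x$ is $\Omega_x$. From now on, translation invariance refers to $\ZZ^2$, and a subscript $x$ on a function or operator denotes translation by $x$.

\begin{lemm}\label{lem:wannier}
The space $\fh\oplus\bar\fh$ has an orthonormal basis consisting of the translates of $8M$ Schwartz functions. Two of them can be taken of the form $\psi_0\oplus0$ and $0\oplus\bar\psi_0$.
\end{lemm}

\begin{proof}
With respect to $2\Gamma$, the Bloch bundle of $\fh$ has complex rank $4M\ge2$ over a two-dimensional torus. It therefore has a smooth unit section, whose Wannier function we call $\psi_0$. Let $\fh_1\subset\fh$ be the orthogonal complement of all $\psi_x$. The bundles of $\fh_1$ and $\bar\fh_1$ have opposite Chern numbers. A complex bundle over the two-torus with Chern number zero has a smooth orthonormal frame \cite{Panati}. Such a frame for $\fh_1\oplus\bar\fh_1$ gives the remaining functions.
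\end{proof}

The one-particle space is $\fk=(\fh\oplus\bar\fh)\otimes\CC^n$, and we call $\CC^n$ the flavor space. The lemma identifies $\fk$ with $\ell^2(\ZZ^2;\CC^{8M}\otimes\CC^n)$. Write $\delta_b$ for its basis vectors and $x_b$ for their sites. The projections $P_+,P_-$ onto the two chiralities act trivially on flavor, and their matrix elements decay faster than any power.

Let $\fA$ be the CAR algebra over $\fk$, generated by the annihilation operators $\hat c(f)$. Let $\fA_\Lambda$ be the subalgebra of the sites in $\Lambda$. We measure locality by
\[
 \|\hat Y\|_*=\|\hat Y\|+\sup_{R\ge0}\,(1+R)^4\dist\bigl(\hat Y,\fA_{[-R,R]^2}\bigr).
\]

\subsection{The Hamiltonian and its ferromagnets}

The $\fh$-components of the basis in Lemma~\ref{lem:wannier} form a family $\{f_a\}$, attached to sites $x_a$, with $\sum_a\kb{f_a}{f_a}=1_\fh$. It consists of the $\psi_x$ and of vectors of norm at most one that are orthogonal to all $\psi_x$. Let $\cS$ be the Fr\'echet space of operators $A$ on $\fh$ for which $\jp{f_a,Af_b}$ decays faster than any power of $\jp{x_a}+\jp{x_b}$. These operators are of trace class. Define $A^\top$ on $\bar\fh$ by $A^\top\bar\psi=\overline{A^\dagger\psi}$, and put
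\begin{gather*}
 \hat E_+(A)=\dG\bigl((A\oplus0)\otimes1\bigr),\qquad
 \hat E_-(A)=\dG\bigl((0\oplus A^\top)\otimes1\bigr),\\
 \hat\rho(A)=\hat E_+(A)+\hat E_-(A)-m\tr A .
\end{gather*}
The operators $\hat E_+(A)$ and $\hat E_-(B)$ commute, and
\begin{equation}\label{eq:comm}
 [\hat E_\pm(A),\hat E_\pm(B)]=\pm\hat E_\pm([A,B]),\qquad \|\hat E_\pm(A)\|\le n\|A\|_1 .
\end{equation}

Let $\varphi$ be the real even distribution with Fourier transform $\widehat V^{1/2}$. Convolution with $\varphi$ is continuous on Schwartz space. Hence $A(\vr)=P\varphi(\cdot-\vr)P$, defined by $\jp{f_a,A(\vr)f_b}=(\varphi*f_a^\dagger f_b)(\vr)$, is a continuous, translation covariant family of self-adjoint elements of $\cS$.

\begin{defi}
The FBI Hamiltonian is the formal sum $\sum_x\hat h_x$, where
\begin{equation}\label{eq:h}
 \hat h_x=\int_{\Omega_x}\hat\rho(A(\vr))^2\,d\vr .
\end{equation}
\end{defi}

On a torus this is the usual momentum space expression; see Appendix~\ref{app:grid}. It is convenient to spread out the energy density by setting
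\[
 \hat e_x=\sum_z\kappa(z)\hat h_{x+z},\qquad \kappa(z)=\text{const}\cdot\jp z^{-8},\qquad \sum_z\kappa(z)=1 .
\]
Then $\hat e_0\ge0$ and $\|\hat e_0\|_*<\infty$. In a translation invariant state, $\hat e_0$ and $\hat h_0$ have the same expectation.

For $q\in Q$, let $X_q$ be the set of pairs $u=(u_+,u_-)$ of orthogonal projections on $\CC^n$ of ranks $q$ and $m-q$. It is a compact connected manifold. Put $X=\bigcup_qX_q$, with the Hilbert--Schmidt distance $|u-v|$. Different $X_q$ are at distance at least one. The \emph{ferromagnet} $\Psi_u$ is the Slater state with one-body density matrix
\[
 \Pi_u=P_+u_++P_-u_- .
\]
Finally, with $\one_0$ the projection onto the site $0$, define
\[
 \hat q_x=\hat E_+(\kb{\psi_x}{\psi_x}),\qquad
 \hat S^\pm=\frac1{4M}\dG(P_\pm\one_0P_\pm),\qquad \hat S=\hat S^+-\hat S^- .
\]
The \emph{labels} $\hat q_x\in\fA_{\{x\}}$ are commuting observables with values in $\{0,\dots,n\}$. In a translation invariant state, the expectations of $\hat S^\pm$ are the fillings of the two chiralities, and that of $\hat S$ is the Chern polarization. For $u\in X_q$ we have
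\begin{equation}\label{eq:ferro}
 \Psi_u(\hat q_x=q)=1,\qquad \Psi_u(\hat S^+)=q,\qquad \Psi_u(\hat S^-)=m-q .
\end{equation}

\subsection{Equilibrium states}

Let $S_\Lambda(\sigma)$ be the von Neumann entropy of $\sigma$ on $\fA_\Lambda$, and put $s_0=8Mn\log2$. We use the following standard facts about lattice fermions \cite{AM}.
\begin{itemize}
\item Even states on disjoint sets of modes have a product, and entropy is additive for such products.
\item For even states, entropy is strongly subadditive, and $|S_{\Lambda\cup\Lambda'}-S_\Lambda|\le s_0|\Lambda'|$.
\item A translation invariant state $\omega$ is even. Its mean entropy $s(\omega)$ is the limit and the infimum of $S_\Lambda(\omega)/|\Lambda|$ over squares. It is affine and upper semicontinuous.
\end{itemize}

A \emph{perturbation} is an even self-adjoint $\hat W\in\fA$ with $\|\hat W\|_*<\infty$. It adds $\sum_x\hat W_x$ to the Hamiltonian. Write $\hat k_x=\hat e_x+\hat W_x$.

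\begin{defi}
An \emph{equilibrium state} at temperature $T\ge0$ is a translation invariant state that attains
\[
 f_*=\min_\omega\bigl(\omega(\hat k_0)-Ts(\omega)\bigr),
\]
where the minimum is over translation invariant states.
\end{defi}

The equilibrium states form a nonempty compact face of the translation invariant states. They are therefore the closed convex hull of the ergodic equilibrium states, which describe the pure phases. Limits of Gibbs states on finite grids are equilibrium states (Lemma~\ref{lem:grid}).

We assume throughout that $T\le1$ and $\|\hat W\|_*\le1$, and we set
\[
 \tau=2\|\hat W\|+2s_0T .
\]

\begin{lemm}\label{lem:var}
For a square $\Lambda$ of side $L$ and an even state $\sigma$, put
\[
 \Phi_\Lambda(\sigma)=\sum_{x\in\Lambda}\sigma(\hat k_x)-TS_\Lambda(\sigma)-f_*L^2 .
\]
Then $\Phi_\Lambda(\sigma)\ge-CL$. If $\omega$ is an equilibrium state, then $\Phi_\Lambda(\omega)\le0$.
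\end{lemm}

\begin{proof}
Tile the plane with copies of $\Lambda$, take the product of the copies of $\sigma|_{\fA_\Lambda}$, and average over translations. The resulting state has mean entropy at least $S_\Lambda(\sigma)/L^2$. Since $\|\hat k_0\|_*\le C$, its energy density is within $C/L$ of $L^{-2}\sum_{x\in\Lambda}\sigma(\hat k_x)$. This proves the first claim. The second follows from $S_\Lambda(\omega)\ge s(\omega)L^2$.
\end{proof}

\section{Properties of the Flat-Band Interacting Hamiltonian}\label{sec:prop}

\subsection{The energy controls one-body operators}

Let $\cS_V\subset\cS$ be the space of operators $\int g(\vr)A(\vr)\,d\vr=P(\varphi*g)P$, where $g$ is a complex Schwartz function.

\begin{lemm}\label{lem:dense}
$\cS_V$ is dense in $\cS$.
\end{lemm}

\begin{proof}
Let $\lambda$ be a continuous linear functional on $\cS$ that vanishes on $\cS_V$. Since $\widehat V>0$, the functions $\varphi*g$ include all Schwartz functions with compactly supported Fourier transform. By continuity, $\lambda(PfP)=0$ for every Schwartz function $f$.

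The numbers $\lambda_{ab}=\lambda(\kb{f_a}{f_b})$ are polynomially bounded, and $\lambda(A)=\sum\lambda_{ab}\jp{f_a,Af_b}$. Write $f_a=F_a\vv$ with $F_a$ entire. The series
\[
 \Xi(\vr,\vr')=\sum_{a,b}\lambda_{ab}\overline{F_a(\vr)}F_b(\vr')
\]
converges locally uniformly, and $\lambda(PfP)=\int f(\vr)|\vv(\vr)|^2\,\Xi(\vr,\vr)\,d\vr$ for $f\in C_c^\infty$. So $\Xi$ vanishes on the diagonal. It is antiholomorphic in $\vr$ and holomorphic in $\vr'$, so it vanishes identically. Hence $\sum\lambda_{ab}\overline{f_a(\vr)}\otimes f_b(\vr')=0$. Integrating against $f_{a'}(\vr)\otimes\overline{f_{b'}(\vr')}$ gives $\lambda_{a'b'}=0$ for all $a',b'$. The Hahn--Banach theorem finishes the proof.
\end{proof}

For a state $\sigma$ write $\|\hat Y\|_\sigma=\sigma(\hat Y^\dagger\hat Y)^{1/2}$. This is a seminorm, and $\|\hat Z\hat Y\|_\sigma\le\|\hat Z\|\,\|\hat Y\|_\sigma$.

\begin{prop}\label{prop:coercive}
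For every $A\in\cS$ we have $\hat\rho(A)^\dagger\hat\rho(A)\le C_A\hat e_0$. If $\tr A=0$, then also $\hat E_\pm(A)^\dagger\hat E_\pm(A)\le C_A\hat e_0$.
\end{prop}

\begin{proof}
Fix a state $\sigma$. No constant below depends on it. For traceless $A$ put $\pp(A)=\max_\pm\|\hat E_\pm(A)\|_\sigma$. If $A,B$ are traceless with trace norm at most one, \eqref{eq:comm} gives
\begin{equation}\label{eq:leibniz}
 \pp([A,B])\le n\bigl(\pp(A)+\pp(B)\bigr).
\end{equation}
Let $\mathcal G$ be the finite set of operators $\kb{f_a}{\psi_0}$ and $\kb{\psi_0}{f_a}$ with $|x_a|\le1$ and $f_a\ne\psi_0$. They are traceless. Define the finite numbers
\[
 K=\sup_x\,\jp x^{-4}\max_{G\in\mathcal G}\pp(G_x),\qquad
 \eta=\sup_x\,\jp x^{-4}\sigma(\hat h_x)^{1/2}\le C\sigma(\hat e_0)^{1/2}.
\]

\emph{Step 1: the set $\mathcal G$ controls all traceless operators.} If $f,g\perp\psi_z$, then
\begin{equation}\label{eq:rankone}
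 \bigl[\kb f{\psi_z},\kb{\psi_z}g\bigr]=\kb fg-\jp{g,f}\,\kb{\psi_z}{\psi_z}.
\end{equation}
Bisect a shortest lattice path from $0$ to $y\ne0$ repeatedly, and use \eqref{eq:leibniz} and \eqref{eq:rankone}. Each of the $O(\log\jp y)$ levels loses a factor $2n$. So $\pp(\kb{\psi_y}{\psi_0})$ and $\pp(\kb{\psi_0}{\psi_y})$ are at most $C\jp y^CK$. One more commutator, with $z=x_a$, gives the bound $C\jp{x_a}^CK$ for $\kb{f_a}{\psi_0}$ and $\kb{\psi_0}{f_a}$ whenever $f_a\ne\psi_0$. A last one, with $z=0$, gives
\[
 \pp\bigl(\kb{f_a}{f_b}-\jp{f_b,f_a}\kb{\psi_0}{\psi_0}\bigr)\le C(\jp{x_a}+\jp{x_b})^CK\qquad\text{for all }a,b.
\]
A traceless $A$ is the sum of these operators with coefficients $\jp{f_a,Af_b}$. Hence $\pp(A)\le|A|_\cS K$ for a fixed continuous seminorm $|\cdot|_\cS$ on $\cS$. Apply this to the translates of $\sigma$ and use $\jp{x+y}\le\jp x\jp y$. We obtain
\begin{equation}\label{eq:step1}
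 \pp(A_x)\le\jp x^4|A|_\cS\,K\qquad(\tr A=0).
\end{equation}

\emph{Step 2: the energy controls $\mathcal G$.} For $B=\int g(\vr)A(\vr)\,d\vr$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:SV}
 \|\hat\rho(B_x)\|_\sigma\le\sum_z\|g\|_{L^2(\Omega_z)}\,\sigma(\hat h_{x+z})^{1/2}\le C_B\jp x^4\eta .
\end{equation}
By Lemma~\ref{lem:dense}, $\cS_V$ contains an element of nonzero trace, and its traceless elements are dense among the traceless elements of $\cS$. Approximate a traceless $A$ in this way and bound the error by \eqref{eq:step1}. For every $\delta>0$ this gives
\[
 \|\hat\rho(A_x)\|_\sigma\le\jp x^4\bigl(C_{A,\delta}\,\eta+\delta K\bigr).
\]
By \eqref{eq:rankone} with $z=(2,2)$, each $G\in\mathcal G$ is a commutator $[G',G'']$ of traceless elements of $\cS$. By \eqref{eq:comm},
\[
 2\hat E_\pm(G)=\hat\rho(G)\pm[\hat\rho(G'),\hat\rho(G'')].
\]
The last two displays give $K\le C_\delta\eta+C\delta K$. Taking $\delta$ small, we get $K\le C\eta$.

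The claims for traceless $A$ now follow from \eqref{eq:step1}. For general $A$, subtract an element of $\cS_V$ with the same trace and use \eqref{eq:SV}.
\end{proof}

Call $x$ a \emph{defect} of a configuration of labels if $\hat q_x\notin Q$, or if $\hat q_x\ne\hat q_y$ for a nearest neighbor $y$. The indicator of this event is at most
\[
 \hat\rho(\kb{\psi_x}{\psi_x})^2+\sum_{y\sim x}(\hat q_x-\hat q_y)^2,
\]
because the operators being squared commute and take integer values. Proposition~\ref{prop:coercive} therefore gives the \emph{Peierls condition}
\begin{equation}\label{eq:peierls}
 \one\{x\text{ is a defect}\}\le C\hat e_x .
\end{equation}

\subsection{An upper bound on the energy}

Put $\Pi_u^\perp=1-\Pi_u$. The number of particles and holes near $x$, relative to $\Psi_u$, is measured by
\[
 \hat\Delta_x(u)=\sum_b\kappa(x_b-x)\Bigl(\hat c^\dagger(\Pi_u^\perp\delta_b)\hat c(\Pi_u^\perp\delta_b)+\hat c(\Pi_u\delta_b)\hat c^\dagger(\Pi_u\delta_b)\Bigr).
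\]
Clearly $\Psi_u(\hat\Delta_x(u))=0$ and $\|\hat\Delta_0(u)\|_*\le C$.

\begin{lemm}\label{lem:upper}
For $u,v\in X$ we have $\hat e_x\le C\hat\Delta_x(u)$ and $\hat\Delta_x(u)\le2\hat\Delta_x(v)+C|u-v|^2$.
\end{lemm}

\begin{proof}
The operator $A^\sharp=(A\oplus A^\top)\otimes1$ commutes with $\Pi_u$, and $\tr(\Pi_uA^\sharp)=m\tr A$. Hence
\[
 \hat\rho(A)=\sum_{a,b}A^\sharp_{ab}\Bigl(\hat c^\dagger(\Pi_u^\perp\delta_a)\hat c(\Pi_u^\perp\delta_b)-\hat c(\Pi_u\delta_b)\hat c^\dagger(\Pi_u\delta_a)\Bigr).
\]
For every state $\sigma$ it follows that
\[
 \|\hat\rho(A)\|_\sigma\le\sum_{a,b}|A^\sharp_{ab}|\bigl(\|\hat c(\Pi_u^\perp\delta_b)\|_\sigma+\|\hat c^\dagger(\Pi_u\delta_a)\|_\sigma\bigr).
\]
Take $A=A(\vr)$. Rapid decay of the matrix elements and the Cauchy--Schwarz inequality give $\hat h_x\le C\hat\Delta_x(u)$. The first claim follows because $\kappa*\kappa\le C\kappa$. The second follows from the triangle inequality for $\|\cdot\|_\sigma$ and $\|\Pi_u-\Pi_v\|\le|u-v|$.
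\end{proof}

In particular $\Psi_u(\hat e_x)=0$. Using $\Psi_u$ as a trial state, we find
\begin{equation}\label{eq:apriori}
 f_*\le\|\hat W\|,\qquad\text{and}\qquad\omega(\hat e_0)\le\tau\quad\text{for every equilibrium state }\omega .
\end{equation}

\subsection{States of zero energy}

\begin{prop}\label{prop:zero}
The states with $\sigma(\hat e_0)=0$ form the closed convex hull of $\{\Psi_u:u\in X\}$.
\end{prop}

\begin{proof}
These states form a closed face of the state space. By the Krein--Milman theorem it suffices to treat a pure one. We work in its irreducible GNS representation, with cyclic vector $\Theta$. Proposition~\ref{prop:coercive} gives $\hat E_+(A)\Theta=(\tr A)\hat q_0\Theta$ for all $A\in\cS$.

Write $\hat c_s(f)$ for the annihilator of $f\in\fh$ with flavor $s$. Along some sequence $x\to\infty$, the operators $\hat c_t^\dagger(\psi_x)\hat c_s(\psi_x)$ converge weakly for all $s,t$. The limits commute with $\fA$, so they are scalars $(u_+)_{st}$, and the matrix $u_+$ is Hermitian. For a Schwartz function $f\in\fh$ we have $\jp{f,\psi_x}\to0$. Taking $A=\kb{\psi_x}f$ and $A=\kb f{\psi_x}$, we get
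\[
 \sum_t\hat c_t^\dagger(\psi_x)\hat c_t(f)\Theta\to0,\qquad
 \sum_t\hat c_t(\psi_x)\hat c_t^\dagger(f)\Theta\to0
\]
in norm. Apply $\hat c_s(\psi_x)$ to the first vector and $\hat c_s^\dagger(\psi_x)$ to the second, and take weak limits. The result is
\[
 \hat c\bigl(f\otimes(1-u_+)\zeta\bigr)\Theta=0,\qquad \hat c^\dagger(f\otimes u_+\zeta')\Theta=0\qquad(\zeta,\zeta'\in\CC^n).
\]
The anticommutator of these two operators is a scalar that kills $\Theta$. So $(1-u_+)u_+=0$, and $u_+$ is a projection. The same argument in $\bar\fh$ produces a projection $u_-$. These annihilation relations characterize the Slater state with density matrix $P_+u_++P_-u_-$. Finally, $\hat\rho(\kb{\psi_0}{\psi_0})\Theta=0$ says that the ranks of $u_+$ and $u_-$ add up to $m$.
\end{proof}

\begin{lemm}\label{lem:compact}
Let $\hat Y\in\fA$ be self-adjoint, with $\Psi_u(\hat Y)\le y$ for all $u\in X$. For each $\delta>0$ there is a constant $C_{\hat Y,\delta}$ such that $\hat Y\le y+\delta+C_{\hat Y,\delta}\,\hat e_0$.
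\end{lemm}

\begin{proof}
Otherwise there are states with $\sigma_j(\hat Y)>y+\delta+j\sigma_j(\hat e_0)$ for $j=1,2,\dots$. A weak-$*$ limit point satisfies $\sigma(\hat e_0)=0$ and $\sigma(\hat Y)\ge y+\delta$. This contradicts Proposition~\ref{prop:zero}.
\end{proof}

\section{The Equilibrium States of the Flat-Band Interacting Hamiltonian}\label{sec:statement}

\subsection{Rigorous statement of Result~\ref{res:main}}

\begin{theo}[Main theorem]\label{thm:main}
Let Assumptions~\ref{ass:band} and \ref{ass:V} hold, and fix integers $n\ge1$ and $0\le m\le2n$. For every $\varepsilon\in(0,\frac14)$ there is a $\tau_0>0$ with the following property. Let $T\ge0$, and let $\hat W$ be a perturbation with $T+\|\hat W\|_*\le\tau_0$. Then for every ergodic equilibrium state $\omega$ there is a $q\in Q$ such that
\[
 \omega(\hat q_0=q)\ge1-\varepsilon,\qquad
 |\omega(\hat S^+)-q|+|\omega(\hat S^-)-(m-q)|\le\varepsilon .
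\]
\end{theo}

\subsection{Long-range order and phase coexistence}

\begin{corr}[Long-range order]\label{cor:lro}
Under the hypotheses of Theorem~\ref{thm:main}, every equilibrium state satisfies
\[
 \inf_{x\in\ZZ^2}\omega(\hat q_0=\hat q_x)\ge1-2\varepsilon .
\]
If $m$ is odd, every ergodic equilibrium state has $|\omega(\hat S)|\ge1-\varepsilon$. If in addition some equilibrium state has zero polarization, there are ergodic equilibrium states $\omega_\pm$ with $\pm\omega_\pm(\hat S)\ge1-\varepsilon$.
\end{corr}

\begin{proof}
The first inequality holds for ergodic states by a union bound, and it passes to their closed convex hull. If $m$ is odd, then $|2q-m|\ge1$ for all $q$. The maximum and minimum of $\omega(\hat S)$ over equilibrium states are attained at ergodic states, which gives the last claim.
\end{proof}

\begin{corr}[First-order transition]\label{cor:first}
Let Assumptions~\ref{ass:band} and \ref{ass:V} hold, and let $0<m<2n$ and $\varepsilon\in(0,\frac14)$. For every sufficiently small $h_0>0$, the following holds when $T+\|\hat W\|_*$ is small enough. There is an $h\in[-h_0,h_0]$ at which the perturbation $\hat W+h\hat S$ has two ergodic equilibrium states whose polarizations differ by at least $2-2\varepsilon$. The free energy is not differentiable in $h$ at this point.
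\end{corr}

\begin{proof}
Since $\|\hat S\|_*<\infty$, Theorem~\ref{thm:main} applies for all $|h|\le h_0$. The free energy $f_*(h)$ is concave. Its left and right derivatives are the largest and smallest polarizations of equilibrium states. These are attained at ergodic states, so they lie within $\varepsilon$ of the set $2Q-m$.

This set contains an integer $\ge1$ and an integer $\le-1$. The corresponding ferromagnets give $f_*(\pm h_0)\le\|\hat W\|-h_0$, while $f_*(0)\ge-\|\hat W\|-s_0T$. If $\tau\le h_0/2$, the derivative therefore decreases from at least $\frac12$ to at most $-\frac12$ across $[-h_0,h_0]$. It must jump between the $\varepsilon$-neighborhoods of two different points of $2Q-m$.
\end{proof}

\section{The Free Energy of a Single Domain}\label{sec:domain}

In this section we fix an even state $\sigma$, a finite square $\Lambda$, and $q\in Q$. No constant depends on these choices. Order $\Lambda$ lexicographically, and let
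\[
 s_x=S_{\{y\in\Lambda:\,y\le x\}}(\sigma)-S_{\{y\in\Lambda:\,y<x\}}(\sigma).
\]
Then $|s_x|\le s_0$. By strong subadditivity, a conditional entropy can only grow when we condition on fewer sites. Hence
\begin{equation}\label{eq:ssa}
 S_D(\sigma)\ge\sum_{x\in D}s_x\qquad(D\subset\Lambda).
\end{equation}
Define three additive set functions on $\Lambda$:
\[
 F(D)=\sum_{x\in D}\bigl(\sigma(\hat k_x)-Ts_x-f_*\bigr),\qquad
 \se(D)=\sum_{x\in D}\sigma(\hat e_x),\qquad
 \sm(D)=\sum_{x\in D}\sigma(\hat q_x\ne q).
\]
We write $|D|$ for the number of sites in $D$. By \eqref{eq:apriori},
\begin{equation}\label{eq:Fe}
 F(\Lambda)=\Phi_\Lambda(\sigma),\qquad F(D)\ge\se(D)-\tau|D| .
\end{equation}
Our aim is to replace the area term in \eqref{eq:Fe} by a small perimeter term when most labels in $D$ equal $q$.

Fix an integer $w\ge2n$. A \emph{cell} is a translate of $\{0,\dots,w-1\}^2$ by a vector in $w\ZZ^2$. Distances between cells are measured in units of $w$, so cells that touch are at distance one.

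\subsection{Measuring the direction of a ferromagnet}

\begin{lemm}\label{lem:estimate}
Each cell carries a measurement by finitely many even projections, with outcome $\tilde u\in X$, such that $\EE|\tilde u-v|^2\le Cw^{-2}$ in every state $\Psi_v$.
\end{lemm}

\begin{proof}
Choose an orthonormal basis of the $2n^2$-dimensional real space of pairs $(\beta_+,\beta_-)$ of Hermitian $n\times n$ matrices. Divide the sites of the cell into $2n^2$ groups of nearly equal size, one for each basis element. At a site $x$ in the group of $\beta$, measure
\[
 \dG\bigl(\kb{\psi_x}{\psi_x}\otimes\beta_+\ \oplus\ \kb{\bar\psi_x}{\bar\psi_x}\otimes\beta_-\bigr).
\]
In $\Psi_v$ the results are bounded and independent, with mean $\tr(\beta_+v_+)+\tr(\beta_-v_-)$. The group averages thus estimate $v$ with mean square error at most $Cw^{-2}$. Let $\tilde u$ be a point of $X$ nearest to this estimate, which at most doubles the error.
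\end{proof}

We use translates of the same measurement in all cells.

\subsection{Gluing}

A \emph{patchwork} assigns to each cell $y$ of the plane a vector $a(y)\in w\ZZ^2$ such that $y-a(y)\subset\Lambda$. The cells with the same value of $a$ form a \emph{patch}, and each patch is finite. Let $t(y)\ge1$ be the distance from $y$ to the nearest cell of another patch. We call $y$ a \emph{seam cell} if $t(y)\le10$. The cost of a seam will be bounded by
\begin{equation}\label{eq:g}
 g(D)=C_0\Bigl(\frac{\log w}{w^2}+\tau\Bigr)|D|+\frac{C_0}w\,\sm(D)+C_w\,\se(D).
\end{equation}

\begin{lemm}\label{lem:glue}
There are a constant $C_0$ independent of $w$ and a constant $C_w\ge1$ with the following property. For every patchwork there is an even state $\sigma'$ such that, for every square $\Lambda'$ of side $L$ made of cells,
\[
 \Phi_{\Lambda'}(\sigma')\le\sum_{y\subset\Lambda'}F(y-a(y))+\sum_{\text{\rm seam cells }y\subset\Lambda'}g(y-a(y))+CL .
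\]
\end{lemm}

\begin{proof}
For each patch take an independent copy $\sigma_a$ of $\sigma$, translated by $a$. We join these copies through a ferromagnet whose direction varies in space.

\emph{Step 1: the interpolating ferromagnet.} In the copy $\sigma_a$, perform the measurement of Lemma~\ref{lem:estimate} on every cell of the patch $a$ with $t=1$. Let $o$ denote all the outcomes, and let $\sigma_a^o$ be the states after measurement. In this proof $\EE$ is the average over $o$.

For each seam cell $y$ choose a cell $y^*$ of the same patch with $t(y^*)=1$ and $|y-y^*|\le9$. At the center of $y$, let $u$ be the outcome in $y^*$. At the centers of all other cells give $u$ a fixed value.

The centers are the vertices of a square grid, and we extend $u$ to the plane in two stages. Along an edge whose end values lie in the same component of $X$, use a constant speed minimal geodesic, chosen by a fixed rule. Along any other edge, keep each end value up to the midpoint. Inside each grid square, let $u$ be constant on rays from the center of the square.

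For neighboring sites at distance $R$ from that center, $|u(x)-u(x')|\le C/(1+R)$. The only exceptions are the $O(w)$ bonds that meet a ray ending at a jump. Summing over the bonds that meet one grid square gives
\begin{equation}\label{eq:dirichlet}
 \sum_{x\sim x'}|u(x)-u(x')|^2\le C\log w+Cw\,\one\{\text{some corner value is not in }X_q\}.
\end{equation}
Moreover, if $u_1,\dots,u_4$ are the corner values of the grid square containing $x$, then
\begin{equation}\label{eq:close}
 |u(x)-v|\le C\max_i|u_i-v|\qquad(v\in X).
\end{equation}
This holds because geodesic and Hilbert--Schmidt distances are comparable on each component.

Let $u_\pm(\cdot)$ act on flavor at the site $x$ by $u_\pm(x)$. Let $\sigma^o_\bullet$ be the gauge invariant quasi-free state with density matrix
\[
 \gamma=\sum_\pm P_\pm u_\pm(\cdot)P_\pm,\qquad\text{so that}\qquad 1-\gamma=\sum_\pm P_\pm(1-u_\pm(\cdot))P_\pm\ge0 .
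\]
For projections $p,p'$, both $(1-p)p'(1-p)$ and $p(1-p')p$ have norm at most $\|p-p'\|^2$. Together with the decay of $P_\pm$, this gives
\[
 \sigma^o_\bullet\bigl(\hat\Delta_x(u(x))\bigr)\le C\sum_z\jp{z}^{-8}|u(x+z)-u(x)|^2 .
\]
The terms with $|z|>w$ contribute $O(w^{-6})$. For the others, telescope along a shortest path and use the Cauchy--Schwarz inequality. Since $\sum_z\jp z^{-6}<\infty$, \eqref{eq:dirichlet} gives, for each cell $y$,
\begin{equation}\label{eq:texture}
 \sum_{x\in y}\sigma^o_\bullet\bigl(\hat\Delta_x(u(x))\bigr)\le C\log w+Cw\sum_{|y'-y|\le2}\one\{u(y')\notin X_q\},
\end{equation}
where $u(y')$ is the value at the center of $y'$.

\emph{Step 2: the glued state.} Let $d(x)$ be the distance from the site $x$ to the nearest site of another patch. Put
\[
 \vartheta(x)=\tfrac\pi2\min\bigl\{1,\max\{0,d(x)/w-4\}\bigr\},\qquad\chi=\sin\vartheta,\qquad\chi_\bullet=\cos\vartheta,
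\]
and let $\chi_a$ be $\chi$ times the indicator of the patch $a$. Then $\chi=0$ on cells with $t\le4$, and $\chi=1$ on cells with $t\ge6$. The unit vector $(\chi_\bullet(x),(\chi_a(x))_a)$ is a $C/w$-Lipschitz function of $x$.

The map $Jf=(\chi_\bullet f,(\chi_af)_a)$ is an isometry of $\fk$ into a direct sum of copies of $\fk$. Pull back the product of $\sigma^o_\bullet$ and all the $\sigma_a^o$ along $\hat c(f)\mapsto\hat c(Jf)$. Call the result $\sigma^o$, and put $\sigma'=\EE\sigma^o$.

The set $\mathcal K=\{\chi=1\}$ contains no measured site. So on $\fA_{\mathcal K}$ the state $\sigma'$ is the product of the restrictions of the $\sigma_a$ to their patches. By \eqref{eq:ssa},
\begin{equation}\label{eq:glue-entropy}
 S_{\Lambda'}(\sigma')\ge\sum_{y\subset\Lambda'}\ \sum_{x\in y}s_{x-a(y)}-2s_0|\Lambda'\setminus\mathcal K| .
\end{equation}

\emph{Step 3: energy in cells with $t\ge8$.} Let $x$ lie in such a cell, in the patch $a$, and let $R_x\ge w$ be its distance from $\mathcal K^c$. The states $\sigma'$ and $\sigma_a$ agree on the square of radius $R_x-1$ around $x$. Hence $|\sigma'(\hat k_x)-\sigma_a(\hat k_x)|\le CR_x^{-4}$.

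Assign $x$ to a cell containing a nearest point of $\mathcal K^c$. This is a seam cell. The errors assigned to one cell add up to at most $C$. The errors of the sites $x\in\Lambda'$ assigned to cells outside $\Lambda'$ add up to at most $CL$.

\emph{Step 4: energy in cells with $t\le7$.} Let $x$ lie in such a cell $y$, in the patch $a$. Since $\hat e_x\ge0$,
\begin{equation}\label{eq:drop}
 \sigma'(\hat k_x)-\sigma_a(\hat k_x)\le\sigma'(\hat e_x)+2\|\hat W\| .
\end{equation}
Let $J^{(x)}$ be $J$ with all cutoffs frozen at their values at $x$. For $f=\Pi_u\delta_b$ or $f=\Pi_u^\perp\delta_b$ we have $\|(J-J^{(x)})f\|\le C\jp{x_b-x}/w$. The one-body density matrix of a product of even states is the direct sum of their density matrices. Lemma~\ref{lem:upper} and $\sum_z\kappa(z)\jp z^2<\infty$ therefore give
\begin{equation}\label{eq:split}
 \sigma^o(\hat e_x)\le C\Bigl(\chi(x)^2\sigma_a^o\bigl(\hat\Delta_x(u(x))\bigr)+\sigma^o_\bullet\bigl(\hat\Delta_x(u(x))\bigr)+w^{-2}\Bigr).
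\end{equation}

The first term occurs only when $t(y)\ge5$. In that case $u(x)$ depends on the outcomes in at most four cells. They belong to the patch $a$ and lie within distance $10$ of $y$. Let $\hat M_j$ be the projections onto their joint outcomes, and let $u^{(j)}$ be the corresponding values of $u(x)$.

Choose even self-adjoint approximations $\hat\Delta_x^w(u)$ of $\hat\Delta_x(u)$, covariantly in $x$, that are supported within distance $w$ of $x$ and have error $O(w^{-4})$. Their support avoids all measured cells. Thus
\[
 \EE\,\sigma_a^o\bigl(\hat\Delta_x(u(x))\bigr)\le\sigma_a(\hat Y)+Cw^{-4},\qquad
 \hat Y=\sum_j\hat M_j\hat\Delta_x^w(u^{(j)}).
\]
The $\hat M_j$ commute with the approximations. By Lemma~\ref{lem:upper}, for every $v\in X$,
\[
 \hat Y\le2\hat\Delta_x^w(v)+C\sum_j|u^{(j)}-v|^2\hat M_j+Cw^{-4}.
\]
So $\Psi_v(\hat Y)\le Cw^{-2}$, by \eqref{eq:close} and Lemma~\ref{lem:estimate}. For fixed $w$, only finitely many pairs $(x,\hat Y)$ can occur up to translation. Lemma~\ref{lem:compact} with $\delta=w^{-2}$ now gives
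\begin{equation}\label{eq:collar}
 \EE\,\sigma_a^o\bigl(\hat\Delta_x(u(x))\bigr)\le Cw^{-2}+C_w\sigma_a(\hat e_x).
\end{equation}

The second term of \eqref{eq:split} is bounded by \eqref{eq:texture}, in which every $y'$ is a seam cell. Let $y'$ belong to the patch $a'$, let $x'\in y'$, and let $\hat M$ be the projection onto the event $u(y')\notin X_q$. Then $\hat M-\one\{\hat q_{x'}\ne q\}$ has expectation at most $Cw^{-2}$ in every $\Psi_v$. For $v\in X_q$ this is Chebyshev's inequality, and otherwise it follows from \eqref{eq:ferro}. Apply Lemma~\ref{lem:compact} and average over $x'\in y'$. We get
\begin{equation}\label{eq:wrong}
 \PP\bigl(u(y')\notin X_q\bigr)\le Cw^{-2}+w^{-2}\sm(y'-a')+C_w\,\se(y'-a').
\end{equation}

\emph{Step 5: summation.} Add \eqref{eq:drop} over the cells with $t\le7$, using \eqref{eq:texture} and \eqref{eq:split}--\eqref{eq:wrong}. Each $y'$ is counted at most $25$ times. For cells $y'$ outside $\Lambda'$ bound the indicator in \eqref{eq:texture} by one, which costs $CL$ in total. Then add the errors of Step 3, and subtract $T$ times \eqref{eq:glue-entropy}. Since $\mathcal K^c$ is contained in the seam cells, this proves the lemma.
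\end{proof}

\subsection{Covering the plane}

For a union of cells $D$, let $\partial D$ be the union of its cells within distance $10$ of a cell outside $D$.

\begin{prop}\label{prop:cover}
For every nonempty union of cells $D\subset\Lambda$,
\[
 F(D)\ge-g(\partial D)-441\,\frac{|\partial D|}{|D|}\,g(D).
\]
\end{prop}

\begin{proof}
Let $D$ and $\partial D$ consist of $N_D$ and $N_\partial$ cells. Give the translates $D+a$, $a\in w\ZZ^2$, independent priorities, uniform in $[0,1]$. Among the $N_D$ translates that contain a cell $y$, let $D+a(y)$ be the one of highest priority. This defines a random patchwork in which $y-a(y)$ is uniform over the cells of $D$.

Let $z$ be a cell of $D\setminus\partial D$. The translate that places $z$ at $y$ contains all $441$ cells within distance $10$ of $y$. If a translate contains one of these cells but not $y$, then that cell lies in the corresponding translate of $\partial D$. So at most $N_D+441N_\partial$ translates contain any of the $441$ cells. If ours has the highest priority among them, then $y$ is not a seam cell. Hence
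\[
 \PP\bigl(y-a(y)=z,\ y\text{ is a seam cell}\bigr)\le\frac1{N_D}-\frac1{N_D+441N_\partial}\le\frac{441N_\partial}{N_D^2}.
\]
For $z\subset\partial D$ the same probability is at most $1/N_D$.

Combine Lemma~\ref{lem:glue} with $\Phi_{\Lambda'}(\sigma')\ge-CL$ from Lemma~\ref{lem:var}. Take expectations, divide by the number of cells in $\Lambda'$, and let $L\to\infty$. This gives
\[
 0\le\frac{F(D)}{N_D}+\frac{g(\partial D)}{N_D}+\frac{441N_\partial}{N_D^2}\,g(D).\qedhere
\]
\end{proof}

\subsection{Choosing the boundary}

We now remove the dependence on the large constant $C_w$. Given $\theta\in(0,\frac18)$, choose first $w$, then an integer $I$, and then an upper bound on $\tau$, so that with $\ell=40Iw$,
\begin{equation}\label{eq:scales}
 \frac{\log w}w\le\theta,\qquad \ell\ge\theta^{-3},\qquad
 \Bigl(1+\frac1{C_w}\Bigr)^{I/4}>1+\frac{\|\hat e_0\|\ell}\theta,\qquad
 \tau(\ell+wC_w)\le\theta .
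\end{equation}
The constants $c,C$ do not depend on these choices.

A \emph{block} is a translate of $\{0,\dots,\ell-1\}^2$ by a vector in $\ell\ZZ^2$. If $G$ is a union of blocks, its \emph{boundary blocks} are those that share a side or a corner with a block outside $G$. Let $b(G)$ be their number.

\begin{prop}\label{prop:domain}
Assume \eqref{eq:scales}. Let $G\subset\Lambda$ be a union of blocks $B$, each satisfying $\sm(B)\le2\theta\ell^2$. Then
\[
 F(G)\ge-C\theta\ell\,b(G).
\]
\end{prop}

\begin{proof}
Assume $G\ne\emptyset$ and write $b=b(G)$. For $0\le i\le I$, let $D_i$ be the union of the cells at distance greater than $10i$ from the cells outside $G$. Then $D_0=G$ and $\partial D_i=D_i\setminus D_{i+1}$ for $i<I$. The set $G\setminus D_I$ lies in the boundary blocks. The set $D_I$ contains the central quarter of each block of $G$.

We claim that for some $i<I$ the set $D=D_i$ satisfies
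\begin{equation}\label{eq:layer}
 |\partial D|\le\frac{4\ell^2b}I,\qquad
 \sm(\partial D)\le\frac{8\theta\ell^2b}I,\qquad
 C_w\,\se(\partial D)\le\theta\ell b+\se(G\setminus D).
\end{equation}
The layers $\partial D_i$ are disjoint, so each of the first two inequalities fails for fewer than $I/4$ indices. The increasing sequence $\theta\ell b+\se(G\setminus D_i)$ grows in total by a factor of at most $1+\|\hat e_0\|\ell/\theta$. It grows by a factor greater than $1+1/C_w$ whenever the third inequality fails. By \eqref{eq:scales}, this also happens fewer than $I/4$ times. The claim follows.

By \eqref{eq:Fe} and $\tau\ell\le\theta$,
\begin{equation}\label{eq:outer}
 F(G\setminus D)\ge\se(G\setminus D)-\theta\ell b .
\end{equation}
If $F(D)\ge0$ we are done. Otherwise \eqref{eq:Fe} gives $\se(D)\le\tau|D|$. Also $\sm(D)\le2\theta|G|\le8\theta|D|$. Hence $g(D)\le C\theta|D|/w$, by \eqref{eq:g} and \eqref{eq:scales}. Since $\ell^2/I=40w\ell$, \eqref{eq:layer} gives
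\[
 |\partial D|\le Cw\ell b,\qquad g(\partial D)\le C\theta\ell b+\se(G\setminus D).
\]
Proposition~\ref{prop:cover} now yields $F(D)\ge-C\theta\ell b-\se(G\setminus D)$. Adding \eqref{eq:outer} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\theta$ be small, and assume \eqref{eq:scales}. Let $\omega$ be an ergodic equilibrium state, and let $\Lambda$ be a square of $N\times N$ blocks, with $N\ge2$ arbitrary. We will see that a wall carries energy at least $c\sqrt\theta\,\ell$ per block. By Proposition~\ref{prop:domain}, the domains can recover only $C\theta\ell$ of it.

\subsection{A weak measurement of a block}

For a block $B$ and $q\in Q$, let $\hat\mu_B^q$ be the fraction of sites in $B$ with $\hat q_x\ne q$. Put $\alpha_\theta(s)=\frac\pi2\min\{1,\max\{0,2s/\theta-1\}\}$ and
\[
 \hat K_{B,q}=\cos\alpha_\theta(\hat\mu_B^q),\qquad
 \hat K_{B,*}=\sin\alpha_\theta\Bigl(\min_{q\in Q}\hat\mu_B^q\Bigr).
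\]
At most one $\hat\mu_B^q$ is below $\theta$, so the squares of these operators add up to one. They define a measurement with outcome $\xi_B\in Q\cup\{*\}$. In a state $\sigma$, the outcome $j$ has probability $p_j=\sigma(\hat K_{B,j}^2)$ and leaves the state $\sigma_j=\sigma(\hat K_{B,j}\,\cdot\,\hat K_{B,j})/p_j$. The outcome $q$ is possible only when $\hat\mu_B^q<\theta$. The outcome $*$ is possible only when $\hat\mu_B^q>\theta/2$ for all $q\in Q$.

\begin{lemm}\label{lem:cost}
For every even state $\sigma$ and every block $B\subset\Lambda$, we have $\sum_jp_j\Phi_\Lambda(\sigma_j)\le\Phi_\Lambda(\sigma)+C/\theta$.
\end{lemm}

\begin{proof}
Write $\hat K_j=\hat K_{B,j}$. Changing one label changes $\hat K_j$ by at most $\pi/(\theta\ell^2)$. Let $\hat Y\in\fA_D$. If the labels in $D$ are replaced by constants, $\hat K_j$ becomes an operator that commutes with $\hat Y$. Therefore
\[
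 \Bigl\|\sum_j\hat K_j\hat Y\hat K_j-\hat Y\Bigr\|\le\sum_j\bigl\|[\hat Y,\hat K_j]\bigr\|\le C\|\hat Y\|\frac{|D\cap B|}{\theta\ell^2}.
\]
Write $\hat k_0$ as a sum over $i\ge0$ of operators of norm at most $C2^{-4i}$ supported in $[-2^i,2^i]^2$. Since $\sum_x|(D+x)\cap B|=|D|\ell^2$, the expected change of $\sum_{x\in\Lambda}\sigma(\hat k_x)$ is at most $C/\theta$.

Let $\varrho$ be the density matrix of $\sigma$ on $\Lambda$. Then $\varrho=\sum_j\varrho^{1/2}\hat K_j^2\varrho^{1/2}$, and the $j$th term has the same eigenvalues as $\hat K_j\varrho\hat K_j$. The upper bound for the entropy of a mixture gives $S_\Lambda(\sigma)\le\sum_jp_jS_\Lambda(\sigma_j)+\log(|Q|+1)$.
\end{proof}

All the $\hat K_{B,j}$ are functions of the commuting labels. So the labels and the outcomes of all blocks can be realized on one probability space: draw the labels from $\omega$, and then draw the $\xi_B$ independently with probabilities $\hat K_{B,j}^2$. Measuring a block reveals $\xi_B$. After any adaptive sequence of measurements of distinct blocks, the law of the labels in the resulting state is their conditional law given the record.

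\begin{lemm}\label{lem:defects}
Almost surely the following hold. If $\xi_B=*$, then $B$ contains at least $\ell\sqrt{\theta/2}$ defects. If $B,B'$ share a side and $\xi_B\ne\xi_{B'}$, then so does $B\cup B'$.
\end{lemm}

\begin{proof}
Suppose $B$ contains $k<\ell\sqrt{\theta/2}$ defects. Then it has a row and a column without defects. All such rows and columns carry one and the same label $q\in Q$. A site with another label lies in one of at most $k$ rows and one of at most $k$ columns. So $\hat\mu_B^q\le k^2/\ell^2<\theta/2$, and $\xi_B\ne*$.

It remains to treat two different outcomes in $Q$. A row of $B\cup B'$ that crosses the common side and has no defect is constant. It thus contains at least $\ell$ sites that disagree with the outcome of their block. There are at most $2\theta\ell^2$ such sites, so at least $(1-2\theta)\ell$ rows contain a defect.
\end{proof}

\subsection{Searching for domain walls}

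Regard the blocks of $\Lambda$ as the vertices of a square grid graph, and encode $*$ as the integer $-1$. An edge is \emph{broken} if $\xi$ takes different values at its ends. Two broken edges are \emph{linked} if they lie on a common plaquette. A \emph{contour} is a connected component of the broken edges under this relation.

The broken edges of a plaquette all belong to one contour. Hence the gradient of $\xi$, restricted to a contour $\gamma$, has zero circulation around every plaquette. It is the gradient of an integer function $\xi^\gamma$ that vanishes at a fixed corner block $B_0$, and
\[
 \xi=\xi_{B_0}+\sum_\gamma\xi^\gamma .
\]
Starting from a known broken edge, we \emph{trace} its contour by repeatedly measuring the blocks of all plaquettes that contain an edge already known to belong to it. This reveals $\gamma$ and $\xi^\gamma$ with at most $6|\gamma|$ measurements. No block is ever measured twice. At each stage define the current guess
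\[
 \tilde\xi=\xi_{B_0}+\sum_{\gamma\text{ traced}}\xi^\gamma,
\]
which is a function of the record.

First measure all boundary blocks of $\Lambda$, and trace every contour that contains an edge between two of them. After this, each untraced $\xi^\gamma$ vanishes on the boundary. Then, as long as some block $B$ satisfies
\[
 \PP(\xi_B\ne\tilde\xi_B\mid\text{record})>\theta,
\]
take the first such block in a fixed order and perform the following \emph{round}. Measure $B$. If $\xi_B\ne\tilde\xi_B$, walk to the right from $B$, measuring each block and tracing the contour of each broken edge crossed. Stop as soon as the updated guess satisfies $\tilde\xi_B=\xi_B$.

\begin{lemm}\label{lem:search}
The search ends after a bounded number of rounds. Let $b$ be the total number of edges in the traced contours. The expected number of measurements is at most $4N+8\,\EE b/\theta$. At the end,
\begin{equation}\label{eq:guess}
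 \PP(\xi_B\ne\tilde\xi_B\mid\text{\rm record})\le\theta\qquad\text{for every block }B\subset\Lambda .
\end{equation}
\end{lemm}

\begin{proof}
A walk stops at the boundary at the latest. Indeed $\xi=\tilde\xi$ there, and the two functions then have equal gradients along the walk. Each round measures a new block or traces a new contour, so the number of rounds is bounded. The stopping rule gives \eqref{eq:guess}.

Suppose a walk stops at its $j$th edge. The contour $\gamma$ just traced changed $\tilde\xi_B$, so $\xi^\gamma(B)\ne0$. Since $\xi^\gamma$ vanishes at the left end of the row, $\gamma$ also contains an edge to the left of $B$. By connectedness, $|\gamma|\ge j$. A round that traces $k$ new edges thus uses at most $1+7k$ measurements.

Given the past, each round traces a new edge with probability greater than $\theta$. So the expected number of rounds is at most $\EE b/\theta$. Adding the initial step gives the bound $4N+7\,\EE b+\EE b/\theta$.
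\end{proof}

\subsection{The free energy balance}

Let $\sigma$ be the even state at the end of the search. Combining Lemmas~\ref{lem:var}, \ref{lem:cost} and \ref{lem:search} with $\ell\ge\theta^{-3}$, we obtain
\begin{equation}\label{eq:upper}
 \EE\,\Phi_\Lambda(\sigma)\le C\theta^{-2}(N+\EE b)\le C\theta\ell\,(N+\EE b).
\end{equation}

For a lower bound, fix the final record and use the set functions of Section~\ref{sec:domain} for $\sigma$. By \eqref{eq:guess}, $\tilde\xi$ takes values in $Q\cup\{*\}$. It changes exactly across the $b$ traced edges. Let $Z$ be the union of the blocks that are ends of traced edges or have $\tilde\xi_B=*$, and let $z$ be their number. For $q\in Q$, let $G_q$ be the union of the remaining blocks with $\tilde\xi_B=q$.

The two ends of a traced edge were measured and gave different outcomes, so Lemma~\ref{lem:defects} applies to them. It applies to a block with $\tilde\xi_B=*$ with conditional probability at least $1-\theta$. Each block lies on at most four edges. So the Peierls condition \eqref{eq:peierls} gives $\se(Z)\ge c\sqrt\theta\,\ell(b+z)$. By \eqref{eq:Fe} and \eqref{eq:scales},
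\begin{equation}\label{eq:wall}
 F(Z)\ge c\sqrt\theta\,\ell\,(b+z)-\theta\ell z .
\end{equation}

If $\tilde\xi_B=q\in Q$, then \eqref{eq:guess} gives
\begin{equation}\label{eq:pure}
 \sigma(\hat\mu_B^q)\le2\theta .
\end{equation}
Hence Proposition~\ref{prop:domain} applies to $G_q$. A boundary block of $G_q$ is either a boundary block of $\Lambda$ or within distance two of an end of a traced edge. Therefore
\begin{equation}\label{eq:domains}
 \sum_{q\in Q}F(G_q)\ge-C\theta\ell\,(N+b).
\end{equation}

The left sides of \eqref{eq:wall} and \eqref{eq:domains} add up to $\Phi_\Lambda(\sigma)$. Comparing with \eqref{eq:upper}, we find $(c\sqrt\theta-C\theta)\,\EE(b+z)\le C\theta N$. For small $\theta$ this gives
\begin{equation}\label{eq:few}
 \EE(b+z)\le C\sqrt\theta\,N,
\end{equation}
uniformly in $N$.

\subsection{Conclusion}

Choose two sites $x,y\in\Lambda$ independently and uniformly. Join their blocks by a path along the row of the first and the column of the second. This path crosses a traced edge with probability at most $2b/N$. One of the two blocks lies in $Z$ with probability at most $2z/N^2$. If neither happens, $\tilde\xi$ has the same value $q\in Q$ on both blocks. So \eqref{eq:pure} gives
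\[
 \frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\sigma(\hat q_x\ne\hat q_y)\le\frac{2b}N+\frac{2z}{N^2}+4\theta .
\]
On functions of the labels, $\EE\sigma=\omega$. By \eqref{eq:few},
\[
 \frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\omega(\hat q_x\ne\hat q_y)\le C\sqrt\theta .
\]
Let $N\to\infty$. By ergodicity, the left side tends to $1-\sum_j\omega(\hat q_0=j)^2$. Hence some $q$ satisfies $\omega(\hat q_0=q)\ge1-C\sqrt\theta$. By \eqref{eq:peierls} and \eqref{eq:apriori}, $\omega(\hat q_0\notin Q)\le C\tau$, so $q\in Q$.

By \eqref{eq:ferro}, the observables $\hat S^+-\hat q_0$ and $\hat S^--m+\hat q_0$ have expectation zero in every $\Psi_u$. By Lemma~\ref{lem:compact} and \eqref{eq:apriori}, their expectations in $\omega$ are at most $\theta+C_\theta\tau$ in absolute value. Thus
\[
 |\omega(\hat S^+)-q|+|\omega(\hat S^-)-(m-q)|\le C\sqrt\theta+C_\theta\tau .
\]
Choose $\theta$ so that $C\sqrt\theta\le\varepsilon/2$. Then choose $w$ and $I$ as in \eqref{eq:scales}. Finally choose $\tau_0$ so that the last condition of \eqref{eq:scales} holds and $C_\theta\tau\le\varepsilon/2$. This proves Theorem~\ref{thm:main}.\qed

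\section{Application of Theorem~\ref{thm:main} to TBG}\label{sec:tbg}

\subsection{The flat bands at a magic angle}

In one valley, the chiral BM Hamiltonian is
\[
 H(\alpha)=\begin{bmatrix}0&D(\alpha)^\dagger\\D(\alpha)&0\end{bmatrix},\qquad
 D(\alpha)=-2i\partial_{\bar z}+\alpha\begin{bmatrix}0&U(\vr)\\U(-\vr)&0\end{bmatrix},
\]
where $z=r_1+ir_2$ and $U$ is a smooth tunneling potential with the symmetries listed in \cite[Section 3]{BLS}. The operator $D(\alpha)$ commutes with twisted translations whose matrices $g_\va$ are diagonal with determinant one. The parameter $\alpha$ is \emph{magic} if $D(\alpha)\psi=0$ has a nonzero Bloch solution at every momentum $\vk$. The structure of these solutions is known from \cite{TKV,LTKV,BHZ}. We include a short proof of what we need, valid for any multiplicity.

\begin{prop}\label{prop:tbg}
If $\alpha$ is magic, then $\fh=\ker_{L^2}D(\alpha)$ satisfies Assumption~\ref{ass:band}, and $0$ is an isolated point of the spectrum of $H(\alpha)$. Moreover $\ker_{L^2}D(\alpha)^\dagger=\mathsf J\bar\fh$, where $\mathsf J=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$.
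\end{prop}

\begin{proof}
A traceless $2\times2$ matrix $B$ satisfies $B^\top\mathsf J=-\mathsf JB$. Hence $D(\alpha)^\dagger\mathsf J\bar\psi=-\mathsf J\overline{D(\alpha)\psi}$, which proves the last claim.

The potential is traceless, so the Wronskian of two Bloch solutions with momenta $\vk,\vk'$ is entire. It is bounded, hence constant, and it vanishes unless $\vk+\vk'\in\Gamma^*$.

The operator $D(\alpha)$ is a Cauchy--Riemann operator, so it defines a holomorphic vector bundle whose holomorphic sections are its solutions. In particular, nonzero solutions have isolated zeros. Comparing two Bloch solutions with a third one of generic momentum shows that all Bloch solutions are pointwise parallel. They span a holomorphic line subbundle $\mathcal L$, which descends to $\RR^2/\Gamma$.

The solutions with momentum $\vk$ are the holomorphic sections of $\mathcal L$ twisted by the flat line bundle of $\vk$. A line bundle of degree at most zero has sections for at most one such twist. So $M=\deg\mathcal L\ge1$. By the Riemann--Roch theorem, the space of solutions has dimension $M$ for every $\vk$.

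The Bloch fibers of $H(\alpha)$ are elliptic, depend analytically on $\vk$, and have kernels of constant dimension. This gives the isolation of $0$ and the smooth local bases. Finally, $\mathcal L$ is holomorphically trivial over the plane, and we take $\vv$ to be a nowhere vanishing holomorphic section.
\end{proof}

The constant unitary $\mathsf J$ does not affect densities, and $\mathsf J\bar g_\va=g_\va\mathsf J$. The second valley is the complex conjugate of the first, and spin doubles everything. So the flat bands have the form $(\fh\oplus\bar\fh)\otimes\CC^n$, with $n=1$ for one valley, $n=2$ for both valleys, and $n=4$ with spin.

\subsection{The projected BM model}

Fix a magic $\alpha_*$. In the first valley consider
\[
 H'=H(\alpha)+\alpha_0H_{AA}+\mu_s\mathcal Z-\mu,
\]
and use its complex conjugate in the second. Here $H_{AA}$ is the smooth same-sublattice tunneling term of the BM model. The operator $\mathcal Z$ is $\pm1$ on the two sublattices, so $\mu_s$ models an aligned substrate, and $\mu$ is a chemical potential.

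For parameters near $(\alpha_*,0,0,0)$, the $2M$ central bands of $H'$ remain isolated. Let $P'$ be the projection onto them, for all spins and valleys that are kept. Let $\delta\hat\rho'(\vr)$ be the electron density projected onto these bands, minus $m/(2n)$ times their density when full. The \emph{projected BM model} is
\begin{equation}\label{eq:pbm}
 \hat H'=\dG(P'H'P')+\int(\varphi*\delta\hat\rho')(\vr)^2\,d\vr .
\end{equation}
At $(\alpha_*,0,0,0)$ it is the FBI Hamiltonian. Let $P_0$ be the value of $P'$ at this point. We identify the range of $P_0$, which is $\fk$, with that of $P'$ by the unitary
\[
 \mathcal U=P'P_0\bigl(1-(P'-P_0)^2\bigr)^{-1/2}.
\]

\begin{theo}\label{thm:tbg}
Let $\alpha_*$ be magic, let $V$ satisfy Assumption~\ref{ass:V}, and let $n\in\{1,2,4\}$, $0\le m\le2n$ and $\varepsilon\in(0,\frac14)$. If $T\ge0$ and
\[
 T+|\alpha-\alpha_*|+|\alpha_0|+|\mu_s|+|\mu|
\]
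is small enough, then \eqref{eq:pbm} satisfies the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:lro}.

Suppose in addition that $m$ is odd, and that $\mu_s=0$ if $n=1$. Then every limit $\omega$ of Gibbs states on $2L\times2L$ momentum grids has
\[
 \omega(\hat S)=0,\qquad\inf_x\omega(\hat q_0=\hat q_x)\ge1-2\varepsilon .
\]
Every ergodic equilibrium state has polarization at least $1-\varepsilon$ in absolute value, and both signs occur.
\end{theo}

\begin{proof}
The Bloch fibers of $P'$ are Riesz projections of an elliptic family. So their integral kernels depend smoothly on position, momentum and the parameters. The functions $\mathcal U\delta_b$ therefore converge to $\delta_b$ in Schwartz space as the parameters tend to $(\alpha_*,0,0,0)$.

In this basis, the matrix of $P'H'P'$ tends to zero. The matrix of $P'\varphi(\cdot-\vr)P'$ tends to that of $A(\vr)^\sharp$, uniformly for $\vr\in\Omega_0$. Both limits hold in all the seminorms of rapid decay. Hence \eqref{eq:pbm} has the form $\sum_x(\hat h_x+\hat W_x)$ with $\|\hat W\|_*\to0$. With Proposition~\ref{prop:tbg}, this proves the first part.

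For the second part we use a symmetry of $H'$. If $\mu_s=0$, take $C_{2z}\mathcal T$, which conjugates, sends $\vr$ to $-\vr$, and exchanges the sublattices. If both valleys are kept, we can instead take time reversal, which conjugates and exchanges the valleys. In either case the symmetry commutes with $P_0$ and $P'$, hence with $\mathcal U$, and it exchanges the two chiralities. Since $V$ is even, it preserves \eqref{eq:pbm} on each finite grid.

The finite Gibbs states therefore have zero polarization. By Lemma~\ref{lem:grid}, their limits are equilibrium states with $\omega(\hat S)=0$. Corollary~\ref{cor:lro} gives the remaining claims.
\end{proof}

\appendix

\section{Finite Momentum Grids}\label{app:grid}

A $2L\times2L$ momentum grid $\mathcal K_L$ corresponds to the torus $\mathbb T_L=\RR^2/2L\Gamma$, which has $L\times L$ sites. The periodizations of the $\delta_b$ form an orthonormal basis of its flat bands. Let $A_L(\vr)$ be the compression to $\fh$, on the torus, of the periodization of $\varphi(\cdot-\vr)$. Parseval's identity gives
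\[
 \int_{\mathbb T_L}\hat\rho(A_L(\vr))^2\,d\vr=\frac1{|\mathbb T_L|}\sum_{\vq\in\mathcal K_L+\Gamma^*}\widehat V(\vq)\,\hat\rho_\vq\,\hat\rho_{-\vq},
\]
where $\hat\rho_\vq$ is $\hat\rho$ of the compression of $e^{-i\vq\cdot\vr}$. For $m=n$, the right side is the FBI Hamiltonian of \cite{BLS,SRML}.

In the periodized basis, the matrix of $A_L(\vr)^\sharp$ is the matrix of $A(\vr)^\sharp$ periodized in both indices. Identify the sites of the torus with a square $\Lambda_L$ centered at the origin. By rapid decay, the Hamiltonian is the sum of the torus translates of an operator $\hat k^{(L)}\in\fA_{\Lambda_L}$ that converges in norm to $\hat h_0$. The same holds for \eqref{eq:pbm}, with limit $\hat h_0+\hat W$. It also holds for the difference $\hat N_+-\hat N_-$ of the particle numbers of the two chiralities, with limit $4M\hat S$.

Let $\omega_L$ be the Gibbs state on the full Fock space of the torus. At $T=0$ it is the normalized projection onto the ground space.

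\begin{lemm}\label{lem:grid}
Every limit point $\omega$ of the $\omega_L$ is an equilibrium state. Along the converging subsequence, $\omega(\hat S)=\lim\omega_L(\hat N_+-\hat N_-)/(4ML^2)$.
\end{lemm}

\begin{proof}
The $\omega_L$ are even and invariant under torus translations. So $\omega$ is translation invariant, and the second claim follows from the norm convergence above.

Let $\omega'$ be any translation invariant state, and use its restriction to $\Lambda_L$ in the finite-volume Gibbs variational principle. Approximating $\hat k^{(L)}$ by a fixed local observable gives
\[
 \omega_L(\hat k^{(L)})-TL^{-2}S_{\Lambda_L}(\omega_L)\le\omega'(\hat k_0)-Ts(\omega')+o(1).
\]
The first term tends to $\omega(\hat k_0)$ along the subsequence. By subadditivity, $\limsup L^{-2}S_{\Lambda_L}(\omega_L)\le S_\Lambda(\omega)/|\Lambda|$ for every fixed square $\Lambda$. So this upper limit is at most $s(\omega)$. Hence $\omega(\hat k_0)-Ts(\omega)\le\omega'(\hat k_0)-Ts(\omega')$.
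\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} H. Araki and H. Moriya, Equilibrium statistical mechanics of fermion lattice systems, \emph{Rev. Math. Phys.} 15 (2003), 93--198.

\bibitem{BHZ} S. Becker, T. Humbert and M. Zworski, Degenerate flat bands in twisted bilayer graphene, arXiv:2306.02909.

\bibitem{BLS} S. Becker, L. Lin and K. D. Stubbs, Exact ground state of interacting electrons in magic angle graphene, arXiv:2312.15314.

\bibitem{Berezin} F. A. Berezin, Covariant and contravariant symbols of operators, \emph{Math. USSR Izv.} 6 (1972), 1117--1151.

\bibitem{TBG5} B. A. Bernevig, B. Lian, A. Cowsik, F. Xie, N. Regnault and Z.-D. Song, Twisted bilayer graphene V, \emph{Phys. Rev. B} 103 (2021), 205415.

\bibitem{BK} M. Biskup and R. Koteck\'y, Forbidden gap argument for phase transitions proved by means of chessboard estimates, \emph{Comm. Math. Phys.} 264 (2006), 631--656.

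\bibitem{BM} R. Bistritzer and A. H. MacDonald, Moir\'e bands in twisted double-layer graphene, \emph{Proc. Natl. Acad. Sci. USA} 108 (2011), 12233--12237.

\bibitem{BKU} C. Borgs, R. Koteck\'y and D. Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, \emph{Comm. Math. Phys.} 181 (1996), 409--446.

\bibitem{BKL} J. Bricmont, K. Kuroda and J. L. Lebowitz, First order phase transitions in lattice and continuous systems: extension of Pirogov--Sinai theory, \emph{Comm. Math. Phys.} 101 (1985), 501--538.

\bibitem{Bultinck} N. Bultinck, E. Khalaf, S. Liu, S. Chatterjee, A. Vishwanath and M. P. Zaletel, Ground state and hidden symmetry of magic-angle graphene at even integer filling, \emph{Phys. Rev. X} 10 (2020), 031034.

\bibitem{DFF} N. Datta, R. Fern\'andez and J. Fr\"ohlich, Low-temperature phase diagrams of quantum lattice systems I, \emph{J. Stat. Phys.} 84 (1996), 455--534.

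\bibitem{KV} J. Kang and O. Vafek, Strong coupling phases of partially filled twisted bilayer graphene narrow bands, \emph{Phys. Rev. Lett.} 122 (2019), 246401.

\bibitem{Kennedy} T. Kennedy, Long range order in the anisotropic quantum ferromagnetic Heisenberg model, \emph{Comm. Math. Phys.} 100 (1985), 447--462.

\bibitem{LTKV} P. J. Ledwith, G. Tarnopolsky, E. Khalaf and A. Vishwanath, Fractional Chern insulator states in twisted bilayer graphene: an analytical approach, \emph{Phys. Rev. Research} 2 (2020), 023237.

\bibitem{Lewin} M. Lewin, Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} 260 (2011), 3535--3595.

\bibitem{TBG4} B. Lian, Z.-D. Song, N. Regnault, D. K. Efetov, A. Yazdani and B. A. Bernevig, Twisted bilayer graphene IV, \emph{Phys. Rev. B} 103 (2021), 205414.

\bibitem{Matheron} G. Matheron, Mod\`ele s\'equentiel de partition al\'eatoire, technical report, Centre de Morphologie Math\'ematique, Fontainebleau, 1968.

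\bibitem{Pan} G. Pan, H. Lu, H. Li, X. Zhang, B.-B. Chen, K. Sun and Z. Y. Meng, Thermodynamic characteristic for correlated flat-band system with quantum anomalous Hall ground state, arXiv:2207.07133.

\bibitem{Panati} G. Panati, Triviality of Bloch and Bloch--Dirac bundles, \emph{Ann. Henri Poincar\'e} 8 (2007), 995--1011.

\bibitem{Serlin} M. Serlin et al., Intrinsic quantized anomalous Hall effect in a moir\'e heterostructure, \emph{Science} 367 (2020), 900--903.

\bibitem{Sharpe} A. L. Sharpe et al., Emergent ferromagnetism near three-quarters filling in twisted bilayer graphene, \emph{Science} 365 (2019), 605--608.

\bibitem{SS} B. Simon and A. D. Sokal, Rigorous entropy-energy arguments, \emph{J. Stat. Phys.} 25 (1981), 679--694.

\bibitem{SBL} K. D. Stubbs, S. Becker and L. Lin, On the Hartree--Fock ground state manifold in magic angle twisted graphene systems, arXiv:2403.19890.

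\bibitem{SRML} K. D. Stubbs, M. Ragone, A. H. MacDonald and L. Lin, The many-body ground state manifold of flat band interacting Hamiltonian for magic angle twisted bilayer graphene, arXiv:2503.20060.

\bibitem{TKV} G. Tarnopolsky, A. J. Kruchkov and A. Vishwanath, Origin of magic angles in twisted bilayer graphene, \emph{Phys. Rev. Lett.} 122 (2019), 106405.

\bibitem{YL} C. Yin and A. Lucas, Robust symmetry breaking in gapless quantum magnets, arXiv:2603.13212.

\bibitem{Zahradnik} M. Zahradn\'ik, An alternate version of Pirogov--Sinai theory, \emph{Comm. Math. Phys.} 93 (1984), 559--581.

\bibitem{Zhang} X. Zhang et al., Quantum Monte Carlo sign bounds, topological Mott insulator and thermodynamic transitions in twisted bilayer graphene model, arXiv:2210.11733.

\end{thebibliography}

\end{document}
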